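# Non-existence of the vanishing noise limit for the 2D Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rough transport noise of Kraichnan type makes the 2D Euler equations with $L^p$ vorticity well posed, however small its intensity. One may therefore hope that sending the intensity to zero selects an Euler solution, or at least a probability measure on solutions. We prove that in general it selects neither. We construct a compactly supported steady flow, with vorticity in $L^p$ for all $p<\infty$, for which the laws of the stochastic solutions have no limit. At a fixed time the flow displays a deformed vortex, and every law for its orientation that is invariant under quarter turns arises along some sequence of intensities. No forcing is used, one datum serves all Hölder exponents of the noise, and a vanishing viscosity may be included.

## 1. Introduction

Consider on $\mathbb R^2$ the equation
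$$d\omega+u\cdot\nabla\omega\,dt+\varepsilon\circ dW\cdot\nabla\omega=\nu\Delta\omega\,dt,\qquad u=\operatorname{curl}^{-1}\omega, \tag{1.1}$$
where $W$ is a divergence-free Kraichnan noise of spatial regularity $\alpha\in(0,1)$. We are mainly interested in $\nu=0$, for which the following is known.

- For $\varepsilon=0$, solutions with bounded vorticity are unique [Yu]. For vorticity in $L^p$ with $p<\infty$, uniqueness fails, both with a force [Vi] and without one [Ch, Co, HQSZ].
- For $\varepsilon>0$, Galeati and Luo [GL] proved uniqueness in law for two modifications of (1.1), and conjectured it for (1.1) itself. After [CM, JL], Bagnara and Galeati [BG, Theorem 1.1] obtained strong existence and pathwise uniqueness for all $\omega_0\in L^p\cap\dot H^{-1}$ with $p\ge1/(1-\alpha)$.

So there are data with many Euler solutions, but with exactly one law for each $\varepsilon>0$. Flandoli's programme [Fl], recalled in the introduction of [GL], proposes the limit $\varepsilon\to0$ as a way of selecting the physical solutions. The model is the theorem of Bafico and Baldi [BB] on one-dimensional ODEs, where the limit exists and is a probability measure on the extremal solutions. In turbulence theory, the spontaneous stochasticity hypothesis likewise asserts that the joint limit of vanishing viscosity and noise exists, although it may be random [MM].

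We show that this limit need not exist, and that its accumulation points can be prescribed almost arbitrarily. Let $\mathsf R_\theta$ denote rotation of vector fields by the angle $\theta$, and let $\mathbb S=\mathbb R/\pi\mathbb Z$.

**Theorem 1.1.** *There is a divergence-free field $u_*\in H^4(\mathbb R^2)$, invariant under rotation by $\pi$ and by no smaller angle, with the following property. For every $\eta>0$ there exist a datum $u_0$, a time $T>0$, a closed set $\mathcal C\subset\mathcal X:=C([0,T];L^2_{\rm loc})$ and a continuous map $\Theta:\mathcal C\to\mathbb S$ such that:*

1. *$u_0$ is a compactly supported steady Euler flow, smooth outside one point, and $\omega_0\in L^p$ for all $p<\infty$.*
2. *Every $u\in\mathcal C$ satisfies $\|u(T)-\mathsf R_{\Theta(u)}u_*\|_{L^2}\le\eta$.*
3. *Let $\mathfrak m$ be any probability measure on $\mathbb S$ invariant under $\theta\mapsto\theta+\pi/2$. There is a sequence $\varepsilon_j\to0$ with the following property. For every noise satisfying Assumption 2.1, all viscosities $0\le\nu_j=O(\varepsilon_j)$ and all corresponding solutions $u^j$ starting from $u_0$, the laws of $u^j$ are tight in $\mathcal X$. Every accumulation point $\mathbf P$ is concentrated on weak Euler solutions belonging to $\mathcal C$, and*
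$$\Theta_\#\mathbf P=\mathfrak m .$$

Taking $\mathfrak m=\frac12(\delta_\theta+\delta_{\theta+\pi/2})$ gives a negative answer to the selection problem.

**Corollary 1.2.** *Let $\nu=0$ and let $W$ be the Kraichnan noise with any $\alpha\in(0,1)$. The laws of the unique solutions $u^\varepsilon$ starting from $u_0$ do not converge as $\varepsilon\to0$. They have uncountably many pairwise singular accumulation points. If $\eta$ is small, the laws of $u^\varepsilon(T)$ do not converge either.*

The datum is specially designed, and we make no claim about typical data.

### 1.1 Strategy of proof

The datum is a sequence of copies of one unstable radial vortex, with rapidly decreasing radii and increasing amplitudes. Their velocities have disjoint supports. For suitable $\varepsilon$, the noise destabilizes a vortex of index $N\gg1$, which deforms with a uniformly distributed phase $\varphi_N$. Its Reynolds stress then destabilizes vortex $N-1$, and so on, until the largest vortex deforms at time about $T$. Along this cascade the phases obey $\varphi_n\approx f_n(\varphi_{n+1})$, where the $f_n$ are deterministic circle maps.

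Our vortex contains an annulus in which its velocity vanishes. If vortex $n+1$ lies outside vortex $n$, then $f_n$ is an isometry. If it lies in this annulus, then $f_n$ is nonlinear. We show that compositions of these maps approximate every circle diffeomorphism commuting with the half turn of $\varphi$. The law of the final phase is approximately the image of the uniform law under a composition whose length is set by $\varepsilon$. We can therefore choose the positions so that these images visit a dense set of measures.

The analytic difficulty is that each vortex must be followed while smaller ones are already turbulent, under a noise that destroys symmetry and compact support. We use only the $L^p$ bounds on the vorticity. They suffice because the unstable amplitude is forced by an expression quadratic in the velocity perturbation.

Section 2 introduces the vortex and its linear theory. Section 3 follows one vortex of the array, and Section 4 proves the theorem.

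### 1.2 Relations with the existing literature

*Zero-noise limits.* Selection is known for certain one-dimensional problems [BB, AF], and for linear transport equations with Kraichnan noise [CLP]. Negative results concern prescribed velocity fields: see [GGS] for trajectories and [CCS] for vanishing diffusivity. Eulerian spontaneous stochasticity has been proved in toy models [MR].

*Non-uniqueness for 2D Euler.* The deterministic skeleton of our construction is that of Hou, Qin, Song and Zhang [HQSZ]. They use arrays of the two-layer neutral vortex, which belongs to the family studied in [CFMS]. They also use the excitation of a larger vortex by the quadrupole of a smaller one, with a Laplace transform of the unstable orbit as transfer coefficient. Related cascades appear in [Ch, Co], and [HQSZ] reports a manuscript proposing two vanishing viscosity limits from one datum. These works treat deterministic perturbations, and we use none of their results. The quiet annulus, the resulting control of phase distributions, and the treatment of noise are what we add.

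*Nonlinear instability.* Lemma 2.5 follows Grenier's method [Gr]. The combination of energy and enstrophy estimates in Section 3 is in the spirit of [BGS].

### 1.3 Notations and conventions

We write $\|\cdot\|$ for the $L^2$ norm and $\langle\cdot,\cdot\rangle$ for the bilinear pairing. The space of divergence-free $L^2$ fields is $H$, and $\Pi$ is the Leray projector. Points and real vector fields are identified with complex numbers when convenient, and $\partial,\bar\partial$ are the Wirtinger derivatives. For $v\in H\cap H^1$, integration by parts gives
$$\mathcal B_\psi(v):=\langle(\operatorname{curl}v)\,v,\nabla\psi\rangle=i\int\big(\partial^2\psi\,v^2-\bar\partial^2\psi\,\bar v^2\big)\,dx. \tag{1.2}$$

Implicit constants never depend on the indices $n,n_0,N$ or on the positions of the vortices. They depend on the noise only in estimates of probabilities and moments.

## 2. Preliminaries

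### 2.1 The noise and the notion of solution

**Assumption 2.1.** $W$ is a centred Gaussian field with $\mathbb E[W_t(x)\otimes W_s(y)]=(t\wedge s)Q(x-y)$, where
$$\hat Q(k)=g(|k|)\Big(I-\frac{k\otimes k}{|k|^2}\Big),\qquad g(|k|)\sim(1+|k|^2)^{-1-\alpha},\quad\alpha\in(0,1).$$

Here $\sim$ means two-sided bounds, so the assumption is invariant under changes of units. We have $Q(0)=2\kappa I$ and $\mathbb E|W_1(x)-W_1(y)|^2\lesssim|x-y|^{2\alpha}$. Moreover [GL, Section 2.1],
$$\mathbb E\Big|\int\langle F,dW\rangle\Big|^2\lesssim\mathbb E\int\|F\|_{L^1}^2\,dt,\qquad\mathbb E\Big\|\int F\,dW\Big\|^2\lesssim\mathbb E\int\|F\|^2\,dt, \tag{2.1}$$
with constants depending only on $\kappa$. As in [GL], we interpret (1.1) in Itô form.

**Definition 2.2.** A solution is an adapted process $u$ with continuous paths in $H$ such that, almost surely, $\|\omega_t\|_{L^p}\le\|\omega_0\|_{L^p}$ for all $t\ge0$ and $p\in[1,\infty)$, and
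$$du+\Pi(\omega u^\perp)\,dt+\varepsilon\,\Pi(\omega\,dW^\perp)=(\nu+\kappa\varepsilon^2)\Delta u\,dt\quad\text{in }H^{-1}.$$

Such solutions are produced by the compactness argument of [GL, Proposition 4.2]. Its approximations obey each $L^p$ bound by [GL, Proposition 3.1], and the argument also applies when $\nu>0$. For the Kraichnan noise and $\nu=0$, they coincide with the unique solution of [BG].

### 2.2 The vortex and its linear theory

Let $\Omega_h$ be the convolution of $\frac32\mathbf 1_{B_1}-\frac12\mathbf 1_{B_{\sqrt3}}$ with a radially nonincreasing mollifier supported in $B_h$. Fix a smooth radial function $\Omega_{\rm ring}$ supported in $4<r<5$, with $\int\Omega_{\rm ring}\,r\,dr=0$ and $\int\Omega_{\rm ring}\,r^{-5}dr\ne0$. Put
$$\Omega=\Omega_h+\beta\,\Omega_{\rm ring},\qquad\beta>0.$$
Its velocity $U=V(r)x^\perp$ vanishes for $2\le r\le4$ and for $r\ge5$. On $I_1=(1-h,1+h)$ we have $\Omega'\le0$, with integral $-3/2$. On $I_2=(\sqrt3-h,\sqrt3+h)$ we have $\Omega'\ge0$, with integral $1/2$.

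Let $X$ be the space of functions $\xi(r,\theta)$ with zero angular mean, normed by $\|\xi\|_X^2=\iint|\xi|^2|\Omega'|\,dr\,d\theta$. Let $\mathcal J\xi$ be the velocity with vorticity $\Omega'\xi/r$, and let $\mathcal Kv=x\cdot v$. This vorticity equals $\operatorname{div}(\Omega'\,\partial_\theta^{-1}\xi\,e_\theta)$. Hence $\mathcal J:X\to H$ and $\mathcal K:H\to X$ both have norm $\lesssim(\sup r|\Omega'|)^{1/2}$.

On fields $\mathcal J\xi$, the Euler operator linearized at $U$ acts as $\mathcal A=-V\partial_\theta-\mathcal{KJ}$. On the angular mode $m\ge1$,
$$\mathcal A_m\xi=-imV\xi-\frac i2\int k(r,s)^m\,\xi(s)\,\Omega'(s)\,ds,\qquad k(r,s)=\min\Big(\frac rs,\frac sr\Big). \tag{2.2}$$

We say that a real group has a *dichotomy* $(\lambda,\varrho)$ if
$$e^{tA}=2\operatorname{Re}(e^{\lambda t}P)+O(e^{\varrho t})\qquad(t\ge0),$$
where $P$ is a rank-one eigenprojection and $\operatorname{Re}\lambda>\varrho$. Dichotomies are stable in the following sense. Suppose $\operatorname{Im}\lambda\notin\pi\mathbb Z$ and $\varrho<\varrho'<\operatorname{Re}\lambda$. After a real bounded perturbation of small norm $\epsilon$, there is a dichotomy with rate $\varrho'$, whose eigenvalue and projection have moved by $O(\epsilon)$. This follows from perturbation theory for the bounded operator $e^A$, by Riesz projections and a contour integral on $|z|=e^{\varrho'}$.

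**Lemma 2.3.** *Fix $h$ small. Uniformly for small $\beta$, $\mathcal A$ has a dichotomy $(\lambda,\rho/40)$, where $\rho=\operatorname{Re}\lambda$ and $\lambda$ is close to $\frac1{4\sqrt3}-\frac i4$. The normalized eigenfunction has the form $\xi(r)e^{2i\theta}$, and*
$$c_{\rm in}:=\int_0^2s^2\xi\,\Omega'\,ds,\qquad c_{\rm out}:=\int_4^5s^{-2}\xi\,\Omega'\,ds$$
*satisfy $|c_{\rm in}|\sim1$ and $|c_{\rm out}|\sim\beta$.*

*Proof.* In (2.2), the first term is skew-adjoint. So are the blocks $I_1\times I_1$ and $I_2\times I_2$ of the integral term. We have $k\le2/3$ on $I_1\times I_2$, and the ring has measure $O(\beta)$ for $|\Omega'|dr$. The symmetric part of $\mathcal A_m$ therefore has norm $\lesssim(2/3)^m+\beta^{1/2}$. This is below $10^{-3}$ for $m>m_0$ and $\beta$ small, with $m_0$ universal.

For $m\le m_0$, replace the radii by $1$ on $I_1$ and by $\sqrt3$ on $I_2$. Replace $V$ there by $1/2$ and $0$ respectively, and discard all terms involving the ring. This changes $\mathcal A_m$ by $O(h+\beta^{1/2})$. The new operator is skew-adjoint on the orthogonal complement of $\mathbf 1_{I_1},\mathbf 1_{I_2}$. On their span it equals
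$$-i\begin{pmatrix}\frac m2-\frac34&\frac14\,3^{-m/2}\\[2pt]-\frac34\,3^{-m/2}&\frac14\end{pmatrix}.$$
The matrix has discriminant $(m/2-1)^2-\frac34\,3^{-m}$, which is negative only for $m=2$. In that case the eigenvalues of the operator are $\pm\frac1{4\sqrt3}-\frac i4$. Stability gives the dichotomy.

In the limiting matrix problem, $c_{\rm in}=\frac32(\xi_2-\xi_1)=6i\lambda\xi_2\ne0$. Hence $|c_{\rm in}|\sim1$. The eigenvalue equation reads
$$(\lambda+2iV(r))\,\xi(r)=-\frac i2\int k(r,s)^2\,\xi(s)\,\Omega'(s)\,ds, \tag{2.3}$$
and we use it to define $\xi(r)$ for all $r>0$. On the ring it gives $\xi=-\frac{i}{2\lambda}c_{\rm in}r^{-2}+O(\beta)$. Therefore
$$c_{\rm out}=-\frac{2i\beta}{\lambda}\,c_{\rm in}\int\Omega_{\rm ring}\,s^{-5}\,ds+O(\beta^2).\qquad\square$$

**The array.** Let $\Lambda$ and $n_0$ be large, and put $\ell_n=\exp(-100^n)$. Given points $y_n$ with $|y_n|\in\{3,6\}$, define
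$$x_{n_0}=0,\qquad x_{n+1}=x_n+\ell_ny_n,\qquad\omega_0=\sum_{n\ge n_0}\Lambda^n\,\Omega\Big(\frac{x-x_n}{\ell_n}\Big). \tag{2.4}$$
The velocities of the summands have disjoint supports. Thus $u_0$ satisfies item 1 of Theorem 1.1.

In *level $n$ units*, the origin is $x_n$, lengths are measured in units of $\ell:=\ell_n$, and times in units of $\Lambda^{-n}$. Vortex $j$ then has amplitude $\Lambda^{j-n}$ and scale $d_j=\ell_j/\ell$. We denote its vorticity by $\Omega_j$, its velocity by $U_j$, and the corresponding copy of $\{r\le2\}\cup\{4\le r\le5\}$ by $K_j$. The set $K_j$ is at distance at least $d_j/2$ from all smaller vortices. Also
$$d_j\ge\ell^{-0.99}\quad(j<n),\qquad\delta:=d_{n+1}=\ell^{99}.$$
Put $\bar\Omega=\sum_{j\le n}\Omega_j$ and $\bar U=\sum_{j\le n}U_j$, and let
$$Lv=-\Pi\big((\operatorname{curl}v)\,\bar U^\perp+\bar\Omega\,v^\perp\big)$$
be the Euler operator linearized at $\bar U$.

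**Proposition 2.4.** *There is $\Lambda_0$, independent of $\beta$, such that the following holds for $\Lambda\ge\Lambda_0$, $n_0$ large and $n\ge n_0$. The operator $L$ has a dichotomy $(\lambda_n,\rho/20)$ on $H$. Its projection is $v\mapsto z_n(v)\mathbf e_n$, with $z_n(v)=\langle\operatorname{curl}v,\psi_n\rangle$. Let $\lambda,\mathbf e,\psi$ denote these objects for the single vortex $\Omega$. Then:*

- *(a) $|\lambda_n-\lambda|+\|\mathbf e_n-\mathbf e\|\lesssim\ell^{0.99}$, $\|\nabla\psi_n\|_{H^k}\lesssim_k1$ and $\|\nabla(\psi_n-\psi)\|_{H^3}\lesssim\ell^{1/2}$.*
- *(b) $z_n(\Delta\bar U)=0$, and $z_n(U_j)=0$ for $j>n$. For $j\le n$, $\int\Omega_j\nabla\psi_n=0$ and $\|\nabla\psi_n\|_{L^2(K_j)}\lesssim d_j^{-2}$.*
- *(c) $\psi$ is a nonzero multiple of $\xi(r)e^{-2i\theta}$. For some $c\ne0$, it equals $c\,(c_{\rm in}x^{-2}+c_{\rm out}\bar x^2)$ on $2<r<4$, and $c\,(c_{\rm in}+O(\beta))x^{-2}$ on $r>5$.*

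*Proof. Step 1: the dichotomy.* Define $X_j,\mathcal J_j,\mathcal K_j$ for each vortex $j\le n$. Work on $\bigoplus_jX_j$ with $\mathcal A=-\bar U\cdot\nabla-\mathcal{KJ}$. By scaling, $\|\mathcal J_j\|+\|\mathcal K_j\|\lesssim\Lambda^{(j-n)/2}$. So the block of all vortices $j<n$ is skew-adjoint up to $O(1/\Lambda)$.

The field $\mathcal J_n\xi$ decays like $|x|^{-2}$. For $j<n$, the field $\mathcal J_j\xi$ is harmonic in $B(0,d_j/2)$. The coupling between vortex $n$ and the others thus has norm $O(\ell^{0.99})$. By Lemma 2.3 and stability, $\mathcal A$ has a dichotomy $(\lambda_n,\rho/20)$. Its eigenvalue, right eigenvector $\xi_n$ and left eigenvector $\pi_n$ are within $O(\ell^{0.99})$ of those for one vortex.

Let $\Phi_t$ be the flow of $\bar U$. It rotates circles rigidly, so $\|\nabla^k\Phi_t\|_\infty\lesssim_k(1+|t|)^k$ for $k\ge1$. Let $S_t$ be the group on $H$ that transports vorticity by $\Phi_t$. By duality with $\dot H^1$, $\|S_t\|\lesssim1+|t|$. Since $L$ is the generator of $S_t$ minus $\mathcal{JK}$, and $L\mathcal J=\mathcal{JA}$, we have
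$$e^{tL}=S_t-\mathcal J\int_0^te^{(t-s)\mathcal A}\,\mathcal KS_s\,ds.$$
This gives the dichotomy on $H$, with
$$\mathbf e_n=\mathcal J\xi_n,\qquad z_n(v)=-\int_0^\infty e^{-\lambda_ns}\,\pi_n(\mathcal KS_sv)\,ds.$$
Replacing $S_s$ by its single-vortex version changes the vorticity of $S_sv$ only on the sets $K_j$ with $j<n$. The change in velocity is harmonic on $B(0,\ell^{-0.99}/2)$. It follows that $\|\nabla(\psi_n-\psi)\|\lesssim\ell^{0.99}$.

*Step 2: regularity.* Up to constants, the adjoint eigenvalue equation is
$$\psi_n=\int_0^\infty e^{-\lambda_ns}\,\chi\circ\Phi_s\,ds,\qquad\chi=\sum_{j\le n}\chi_j,\qquad\chi_j=\Delta^{-1}\operatorname{div}(\Omega_j\nabla^\perp\psi_n). \tag{2.5}$$
We have $\|\nabla\chi\|_{H^{k+1}}\lesssim_k\|\nabla\psi_n\|_{H^k}$. Induction bounds all these norms, and interpolation completes (a).

For a single vortex, (2.3) says that $\xi e^{-2i\theta}$ solves (2.5). The eigenvalue is simple, so this proves (c).

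*Step 3: proof of (b).* The functional $z_n$ vanishes on $\ker L$. This kernel contains $\Delta\bar U$, the fields $U_j$ for $j>n$, and the translation modes $\partial_iU_j$ for $j\le n$. This gives the three identities.

Put $p_j=d_j^2\|\nabla\psi_n\|_{L^2(K_j)}$. For $i>j$, the field $\Omega_i\nabla^\perp\psi_n$ has mean zero. Therefore $|\nabla\chi_i|\lesssim\Lambda^{i-n}p_i\,d_j^{-3}$ on $K_j$. For $i\le j$, we simply use $\|\nabla\chi_i\|\lesssim\Lambda^{i-n}p_i\,d_i^{-2}$. Since $\Phi_s$ preserves $K_j$, (2.5) gives
$$p_j\lesssim\sum_{i\le n}\Lambda^{i-n}p_i\lesssim1+\Lambda^{-1}\max_ip_i,$$
with a constant independent of $\Lambda$. The last term is absorbed for large $\Lambda$. $\square$

### 2.3 The unstable orbit and the choice of parameters

**Lemma 2.5.** *There is an Euler solution $u^*\in C(\mathbb R;H^4)$, invariant under $\mathsf R_\pi$, such that*
$$\|u^*(t)-U-2\operatorname{Re}(e^{\lambda t}\mathbf e)\|_{H^4}\lesssim e^{2\rho t}\qquad(t\le0).$$
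*Its vorticity is bounded and supported in a ball of radius $\lesssim1+t_+$. Moreover $\|u^*(t)\|=\|U\|$ and $\|\nabla u^*(t)\|_\infty\le Ce^{Ct_+}$. The constants are uniform in $\beta$.*

*Proof.* Let $L$ refer to the single vortex. Put $v_1=2\operatorname{Re}(e^{\lambda t}\mathbf e)$, and solve recursively
$$(\partial_t-L)v_k=-\sum_{i+j=k}\Pi\big((\operatorname{curl}v_i)\,v_j^\perp\big).$$
The right side is a finite sum of exponentials $e^{pt}$ with $\operatorname{Re}p=k\rho$. For $k\ge2$ we can therefore apply the resolvent of $L$. The vorticity $w$ of each coefficient $v$ solves $(p+U\cdot\nabla)w=w_0-v\cdot\nabla\Omega$, where $w_0$ is the source. Integrating along the flow and bootstrapping shows that it is smooth and supported in $\operatorname{supp}\nabla\Omega$. The same holds for $\mathbf e$.

For $t$ sufficiently negative, $v_1+\dots+v_k$ has $H^5$ norm at most $1$. Adding $U$ gives an Euler solution up to an error $O(e^{(k+1)\rho t})$ in $H^4$. Let $D$ be the difference between this approximation and the exact solution that agrees with it at time $-t'$. The standard energy estimate gives
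$$\tfrac d{dt}\|D\|_{H^4}\le C(1+\|D\|_{H^4})\|D\|_{H^4}+C_ke^{(k+1)\rho t},$$
with $C$ independent of $k$. Choose $(k+1)\rho>2C$. Then $\|D\|_{H^4}\lesssim e^{(k+1)\rho t}$ up to a fixed negative time, uniformly in $t'$. Let $t'\to\infty$ along a subsequence, and continue the limit globally.

The construction preserves the symmetry. Particles move radially at speed $\lesssim\min(e^{\rho t},1)$, which gives the support bound. The remaining assertions are classical for 2D Euler [MB]. $\square$

Define
$$q(s)=\int\bar x^2\operatorname{curl}u^*(s)\,dx,\qquad\Sigma(s)=\int\overline{u^*(s)}^{\,2}\,dx.$$
By (1.2), $\Sigma=\frac i2q'$. The function $\Sigma$ is bounded, and is $O(e^{\rho s})$ for $s\le0$. Furthermore,
$$q(s)=2\pi(c_{\rm in}+O(\beta))\,e^{\lambda s}+O(e^{2\rho s})\qquad(s\le0). \tag{2.6}$$
For $0<\operatorname{Re}p<\rho$, put
$$Y_+(p)=\int_{\mathbb R}e^{-ps}\,\Sigma(s)\,ds,\qquad Y_-(p)=\int_{\mathbb R}e^{-ps}\,\overline{\Sigma(s)}\,ds.$$
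Integrating by parts and using (2.6), these functions extend meromorphically to $0<\operatorname{Re}p<2\rho$. They have poles at $\lambda$ and $\bar\lambda$ respectively, with residues bounded away from zero. Their regular parts are locally bounded, uniformly in $\beta$.

Evaluating $Y_\pm$ at $\lambda/\Lambda$, we set
$$\Xi_y(\varphi)=i\big(\partial^2\psi(y)\,Y_-e^{-i\varphi}-\bar\partial^2\psi(y)\,Y_+e^{i\varphi}\big),\qquad b=-\frac{\bar\partial^2\psi(3)\,Y_+}{\partial^2\psi(3)\,Y_-},$$
and
$$f(\varphi)=\varphi-\operatorname{Im}\big(\gamma\log(1+be^{2i\varphi})\big),\qquad\gamma=\bar\lambda/\rho.$$

**Lemma 2.6.** *One can choose $\beta$ and $\Lambda\ge\max(\Lambda_0,10^6)$ so that $Y_-\ne0$, $|b|\le1/2$, $1/2\le f'\le2$, and $1/f'$ has nonzero Fourier coefficients at the frequencies $2$ and $4$.*

*Proof.* By Montel's theorem, $\lambda$ and $Y_-$ converge along a sequence $\beta\to0$. The limit of $Y_-$ has a pole, so its zeros are isolated. Hence there is an interval of admissible $\Lambda$ on which $|Y_-(\lambda/\Lambda)|\gtrsim1$ and $|Y_+(\lambda/\Lambda)|\lesssim1$, uniformly for small $\beta$ in the sequence. For each such $\beta$, choose $\Lambda$ in this interval with $Y_+(\lambda/\Lambda)\ne0$.

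By Proposition 2.4(c) and Lemma 2.3, $0<|b|\lesssim\beta$. Finally,
$$1/f'=1+2|\gamma b|^2+2\operatorname{Re}\big(\gamma be^{2i\varphi}+(\gamma^2-\gamma)b^2e^{4i\varphi}\big)+O(|b|^3),$$
and $\gamma$ is close to $1+i\sqrt3$. It suffices to take $\beta$ small. $\square$

We now fix $\beta$ and $\Lambda$. We also fix $s_0\le0$ with $q(s_0)\ne0$, and set $u_*=u^*(s_0)$. The second angular mode of its vorticity is nonzero, so
$$\|\mathsf R_\theta u_*-\mathsf R_{\theta'}u_*\|\sim|e^{2i\theta}-e^{2i\theta'}|. \tag{2.7}$$

## 3. Destabilization of one vortex

Let $N$ be large, $\varepsilon=\ell_{N+1}$ and $\nu=O(\varepsilon)$. Let $u$ be a solution starting from (2.4). Fix $n_0\le n\le N$ and use level $n$ units. The perturbation $v=u-\bar U$, with $w=\operatorname{curl}v$, solves
$$dv=\big[Lv-\Pi(wv^\perp)+\tilde\nu\Delta u\big]dt-dM,\qquad M_t=\sigma\int_0^t\Pi(\omega\,d\tilde W^\perp). \tag{3.1}$$
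Here $\sigma=\varepsilon\ell^{-1}\Lambda^{-n/2}$ and $\tilde\nu=(\nu+\kappa\varepsilon^2)\ell^{-2}\Lambda^{-n}$, and $\tilde W$ has covariance $Q(\ell\,\cdot)$.

We work up to time $\bar t=400\rho^{-1}\log(1/\ell)$. On this interval, $e^{\lambda_nt}=e^{\lambda t}(1+O(\ell^{0.99}\bar t))$. We use three parameters:
$$(\mu,B,\mu_0)=\begin{cases}(\ell^{97},\ \ell^{97},\ \ell^{97})&n=N,\\(\delta^2,\ \ell^{-1}\delta^4,\ \delta^5)&n<N.\end{cases}$$
They will bound, respectively, the part of $v$ outside the unstable mode, the initial size of that mode, and the noise. For $N$ large they satisfy
$$\tilde\nu\bar t\le\mu_0\le B\le\mu,\qquad\mu^2\le\ell B,\qquad\delta^2\le\mu\le\ell^{97}.$$

### 3.1 Basic estimates

Initially $\|v\|\lesssim\delta^2$ and $\|w\|\lesssim\delta$, and $z_n(v)=0$ by Proposition 2.4(b). At all times,
$$\|\omega\|+\|u\|_\infty\lesssim\ell^{-1},\qquad\|v\|_\infty\lesssim(\|v\|+\mu)^{1/2}. \tag{3.2}$$
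The first bound comes from Definition 2.2 and the change of units.

For the second, take $p=100^n=\log(1/\ell)$. In the original units,
$$\|\omega_0\|_{L^p}\lesssim\sum_j\Lambda^j\exp(-2\cdot100^{j-n})\lesssim\Lambda^n.$$
Hence $\|w\|_{L^p}\lesssim1$ in level $n$ units. Splitting the Biot–Savart kernel smoothly at radius $R$ gives $\|v\|_\infty\lesssim R^{-1}\|v\|+R^{1-2/p}\|w\|_{L^p}$. Choose $R=(\|v\|+\mu)^{1/2}$ and note that $\mu^{-1/p}\lesssim1$.

Let $J$ be a mollifier at scale $\sqrt\mu$, and set
$$Z_t=\sigma\int_0^te^{-\lambda_ns}\langle\omega\nabla\psi_n,d\tilde W_s\rangle.$$
Let $\mathcal G_n$ be the event that, for all integers $k\ge0$ and $k\le t\le(k+1)\wedge\bar t$,
$$\|M_t\|+\Big\|\int_k^te^{(k-s)L}J\,dM_s\Big\|+|Z_t|\le\mu_0.$$
By (2.1), (3.2) and Doob's inequality, $\mathbb P(\mathcal G_n^c)\lesssim\bar t^{\,2}\varepsilon^2\ell^{-4}\mu_0^{-2}$. This is $O(\bar t^{\,2}\ell^2)$ for $n=N$, and $O(\varepsilon)$ for $n<N$. Therefore
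$$\mathbb P\Big(\bigcap_{n_0\le n\le N}\mathcal G_n\Big)\to1\qquad(N\to\infty). \tag{3.3}$$
The rest of this section is pathwise on $\mathcal G_n$.

Every $\zeta\ne0$ can be written as $\zeta=e^{i\varphi}e^{-\lambda\tau}$, where
$$\tau(\zeta)=\rho^{-1}\log(1/|\zeta|),\qquad\varphi(\zeta)=\operatorname{Im}(\gamma\log\zeta)\in\mathbb R/2\pi\mathbb Z.$$
Define
$$v^\zeta(t)=\mathsf R_{-\varphi/2}\,u^*(t-\tau)-U,\qquad a(t)=|\zeta|e^{\rho t}.$$
For $t\le\tau$, Lemma 2.5 gives $v^\zeta=2\operatorname{Re}(\zeta e^{\lambda t}\mathbf e)+O(a^2)$ in $H^4$.

For $t\le\tau+\sqrt n$, the vorticity of $v^\zeta$ is supported away from the larger vortices. So $\bar U+v^\zeta$ solves the Euler equations with the force $\mathfrak r=\Pi\big((\bar\Omega-\Omega)(v^\zeta)^\perp\big)$. Since $v^\zeta$ decays like $|x|^{-2}$,
$$\|\mathfrak r\|_{H^1}\lesssim\ell^{0.99}a\quad(t\le\tau),\qquad\|\mathfrak r\|\lesssim n^C\ell^{0.99}\quad(t\le\tau+\sqrt n). \tag{3.4}$$

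Let $v^\flat$ be either $0$, with $\mathfrak r=0$, or $v^\zeta$ restricted to $t\le\tau$. Here $\zeta$ may depend on the sample in an arbitrary way. Put $D=v-v^\flat$ and $\omega^\flat=\bar\Omega+\operatorname{curl}v^\flat$, and define
$$\mathcal E=\|\omega_0\|^2-2\langle\omega,\omega^\flat\rangle+\|\omega^\flat\|^2\ \ge\ \|\operatorname{curl}D\|^2.$$
Finally, let $P_nv=2\operatorname{Re}(z_n(v)\mathbf e_n)$.

**Lemma 3.1.** *Let $(P,\varrho)$ be either $(I,\rho)$ or $(I-P_n,\rho/20)$. For $t'\le t\le\bar t$,*
$$\mathcal E(t)^{1/2}\lesssim\mathcal E(t')^{1/2}+\sqrt\mu+\int_{t'}^t\big(\|D\|+\|\mathfrak r\|_{H^1}\big)\,ds, \tag{3.5}$$
$$\|PD(t)\|\lesssim e^{\varrho(t-t')}\big(\|D(t')\|+\mu\big)+\sqrt{\mu\,\mathcal E(t)}+\int_{t'}^te^{\varrho(t-s)}F(s)\,ds, \tag{3.6}$$
*where*
$$F=(\|v\|+\mu)^{1/2}\mathcal E^{1/2}+\big(\|\operatorname{curl}v^\flat\|_\infty+\sqrt\mu\big)\|D\|+\|\mathfrak r\|.$$

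*Proof.* Test the vorticity equation against $\omega^\flat$. The inviscid contribution to $d\mathcal E/dt$ is
$$-2\langle\operatorname{curl}D,\ D\cdot\nabla\omega^\flat+\operatorname{curl}\mathfrak r\rangle.$$
The viscous contribution is $O(\tilde\nu(1+\mathcal E^{1/2}))$. After integrating by parts in time, the noise contributes at most
$$C\sup\|M\|\Big(\sup\|\nabla\omega^\flat\|+\int\|\nabla\partial_t\omega^\flat\|\,ds\Big)\lesssim\mu.$$
This step does not require $\omega^\flat$ to be adapted. We obtain (3.5).

Next,
$$dD=\big[LD-\Pi\big((\operatorname{curl}D)v^\perp+(\operatorname{curl}v^\flat)D^\perp\big)-\mathfrak r+\tilde\nu\Delta u\big]dt-dM.$$
Apply $J$. Since $\nabla\bar U$ and $\nabla\bar\Omega$ are bounded, we have
$$\|[J,L]D\|\lesssim\sqrt\mu\,\|D\|_{H^1},\qquad\tilde\nu\|J\Delta u\|\lesssim\sqrt{\mu\mathcal E}+\mu,\qquad\|D-JD\|\lesssim\sqrt{\mu\mathcal E}.$$
Now use Duhamel's formula for $JD$, together with (3.2) and Proposition 2.4. Split the stochastic convolution into unit intervals. On $\mathcal G_n$, it is a sum of terms $e^{(t-k)L}h_k$ with $\|h_k\|\le2\mu$. This proves (3.6). $\square$

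### 3.2 Linear growth and nonlinear exit

Define $t_1$ and $\zeta$ by
$$Be^{\rho t_1}=\sqrt\mu,\qquad\zeta=e^{-\lambda_nt_1}z_n(v(t_1)).$$
Note that $\mu^{-1/2}\le e^{\rho t_1}\le\mu^{-3/2}$.

**Proposition 3.2.** *Suppose that $e^{\rho t_0}\le\ell^{-1/4}$ and that $\|v\|\le C_0\mu$ on $[0,t_0]$, where $C_0$ is fixed. With $v^\flat=0$, we have $\|v\|+\mathcal E^{1/2}\lesssim\sqrt\mu$ on $[0,t_1]$. Moreover $|\zeta|\lesssim B$, $\|(I-P_n)v(t_1)\|\lesssim\mu^{3/4}$, and*
$$\zeta=Z_{t_1}+\int_0^{t_0}e^{-\lambda_ns}\,\mathcal B_{\psi_n}(v)\,ds+O\big(\mu^2e^{-\rho t_0}+B\sqrt\mu\big). \tag{3.7}$$

*Proof.* Apply $z_n$ to (3.1) and use Proposition 2.4(b). This gives
$$e^{-\lambda_nt}z_n(v(t))=Z_t+\int_0^te^{-\lambda_ns}\big(\mathcal B_{\psi_n}(v)+\tilde\nu z_n(\Delta v)\big)\,ds. \tag{3.8}$$
By (1.2) and Proposition 2.4(a), $|\mathcal B_{\psi_n}(v)|\lesssim\|v\|^2$ and $|z_n(\Delta v)|\lesssim\|v\|$.

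Let
$$y(t)=\mu e^{\rho(t-t_0)/10}+Be^{\rho t},$$
so that $\mu\le y\le2\sqrt\mu$ on $[t_0,t_1]$. Suppose $\|v\|\le C_1y$ on $[t_0,t]$, where $C_1\ge\max(2C_0,1)$.

By (3.5), starting from time zero, $\mathcal E^{1/2}\lesssim\sqrt\mu+C_1y$. Consequently
$$F\lesssim(C_1y)^{1/2}\sqrt\mu+(C_1y)^{3/2}\lesssim\big(C_1^{1/2}+C_1^{3/2}\mu^{1/4}\big)y.$$
By (3.6), $\|(I-P_n)v\|$ obeys the same bound. By (3.8), $|z_n(v)|\lesssim(1+C_1^2\ell)Be^{\rho t}$. Altogether,
$$\|v\|\le C\big(C_1^{1/2}+C_1^2\ell\big)y.$$
Choose $C_1$ large, and then $n_0$ large. The right side is at most $C_1y/2$, so by continuity the assumed bound holds on all of $[t_0,t_1]$.

We now have $F\lesssim\sqrt{\mu y}$. So (3.6) gives
$$\|(I-P_n)v(t_1)\|\lesssim\mu e^{\rho t_1/10}+\mu^{3/4}\lesssim\mu^{3/4}.$$
Finally, $\int_{t_0}^{t_1}e^{-\rho s}y^2\,ds\lesssim\mu^2e^{-\rho t_0}+B\sqrt\mu$, and the viscous term in (3.8) is $O(B\sqrt\mu)$. This proves (3.7). $\square$

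**Proposition 3.3.** *Suppose in addition that $|\zeta|\ge\ell^4B$. Then $t_1<\tau=\tau(\zeta)\le\bar t-\sqrt n$, and*
$$\sup_{0\le t\le\tau+\sqrt n}\|v(t)-v^\zeta(t)\|\le\ell^{1/2}. \tag{3.9}$$

*Proof.* The bounds on $\tau$ follow from $\ell^{399}\le|\zeta|\lesssim B$. On $[0,t_1]$, both fields are $O(\sqrt\mu)$.

*Step 1: the interval $[t_1,\tau]$.* Take $v^\flat=v^\zeta$. We have $\ell^4\sqrt\mu\le a(t_1)\lesssim\sqrt\mu$. By Propositions 2.4 and 3.2,
$$\frac{\|D(t_1)\|}{a(t_1)}\lesssim\mu^{1/4}\ell^{-4}+\ell^{0.99}\bar t\lesssim\ell^{0.99}\bar t.$$
Changing the reference from $0$ to $v^\zeta$ adds $\|\operatorname{curl}v^\zeta\|^2-2\langle w,\operatorname{curl}v^\zeta\rangle$ to $\mathcal E$. Hence $\mathcal E(t_1)\lesssim\mu$ still holds.

Put $d(t)=\sup_{[t_1,t]}\|D\|/a$. While $d\le1$, (3.4) and (3.5) give
$$\mathcal E^{1/2}\lesssim\sqrt\mu+a\,(d+\ell^{0.99}),\qquad F\lesssim\sqrt{\mu a}+a^{3/2}d+\ell^{0.99}a.$$
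Use (3.6) with $P=I$ and divide by $a(t)$:
$$d(t)\lesssim\ell^{0.99}\bar t+\int_{t_1}^ta(s)^{1/2}d(s)\,ds.$$
Since $\int_{-\infty}^\tau a^{1/2}\,ds\lesssim1$, Grönwall's lemma gives $d(\tau)\le\ell^{0.9}$.

*Step 2: the interval $[\tau,\tau+\sqrt n]$.* Write $u^\flat=\bar U+v^\zeta$ and $\omega^\flat=\operatorname{curl}u^\flat$. Let $J'$ be a symmetric mollifier at scale $\mu$, and put $E=J'(D+M)$. Then
$$\partial_tE=J'\big[-\Pi(\omega u^\perp-\omega^\flat u^{\flat\perp})-\mathfrak r+\tilde\nu\Delta u\big].$$
By (3.2), the nonlinear terms have norm $O(\ell^{-2})$. Also
$$\|E-D\|+\|J'E-D\|\lesssim\mu/\ell,\qquad\|\nabla J'E\|\lesssim1/\ell.$$
We have the usual identity $\langle D,\omega u^\perp-\omega^\flat u^{\flat\perp}\rangle=\langle D,D\cdot\nabla u^\flat\rangle$. Therefore
$$\tfrac d{dt}\|E\|^2\lesssim(1+\|\nabla u^\flat\|_\infty)\|E\|^2+\|\mathfrak r\|^2+\mu\ell^{-3}.$$
By Lemma 2.5, the Grönwall factor is at most $\exp(Ce^{C\sqrt n})$. This is smaller than $\ell^{-0.1}=\exp(0.1\cdot100^n)$ for $n_0$ large, and (3.9) follows. $\square$

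## 4. Proof of Theorem 1.1

### 4.1 The cascade of phases

Let $\delta_n=\ell_{n+1}/\ell_n$, and define
$$f_n(\phi)=\varphi\big(\Lambda\delta_n^4\,\Xi_{y_n}(\phi)\big),\qquad\vartheta_n=e^{-\rho\sqrt n/\Lambda}.$$
The sequence $\vartheta_n$ is summable. The function $\varphi$ turns products into sums, so Proposition 2.4(c) gives two kinds of steps.

- If $|y_n|=6$, then $|\Xi_{y_n}|$ is a fixed positive constant, and $f_n(\phi)=c-\phi$. Any value of $c$ can be obtained by choosing $\arg y_n$.
- If $y_n=3$, then $|\Xi_{y_n}|\sim1$, and $f_n(\phi)=c_n-f(\phi)$ for some constant $c_n$. We call such a step *nonlinear*.

We use only these two kinds.

**Proposition 4.1.** *For $n_0$ large and each large $N$, there is a uniformly distributed random angle $\hat\varphi$ such that the following holds with probability tending to one as $N\to\infty$. Estimate (3.9) holds at every level $n_0\le n\le N$, with amplitudes $\zeta_n=e^{i\varphi_n}e^{-\lambda\tau_n}$. Moreover $\varphi_N=\hat\varphi+O(\vartheta_N)$, and for $n<N$,*
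$$\varphi_n=f_n(\varphi_{n+1})+O(\vartheta_n),\qquad\tau_n=\frac{\tau_{n+1}}\Lambda-\frac1\rho\log\big|\Lambda\delta_n^4\,\Xi_{y_n}(\varphi_{n+1})\big|+O(\vartheta_n). \tag{4.1}$$

*Proof.* We work on the event in (3.3).

*Step 1: the noise destabilizes vortex $N$.* Proposition 3.2 applies with $t_0=0$. It gives $\zeta_N=Z_{t_1}+O(\ell^{145})$. Define
$$\Gamma=\sigma\int_0^{t_1}e^{-\lambda_Ns}\langle\Omega\nabla\psi,d\tilde W_s\rangle.$$
The noise is isotropic and $\psi$ is a pure angular mode, so $\Gamma$ is a circularly symmetric complex Gaussian. Hence $\hat\varphi:=\varphi(\Gamma)$ is uniform.

The field $\Omega\nabla\psi$ is compactly supported and has nonzero curl. By analyticity, the Fourier transform of its solenoidal part does not vanish identically on $1\le|k|\le2$. There the spectrum of $\tilde W$ is $\gtrsim\ell^{2\alpha}$. So the standard deviation $\varsigma$ of $\Gamma$ satisfies $\varsigma\gtrsim\sigma\ell^\alpha$. In particular $\varsigma\ge\varepsilon=\ell^{100}$ for large $N$.

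The difference $Z_{t_1}-\Gamma$ is a stochastic integral with integrand
$$w\nabla\psi_N+\Omega\nabla(\psi_N-\psi)+\sum_{j<N}\Omega_j\nabla\psi_N.$$
On $\mathcal G_N$ we have $\|w\|\lesssim\sqrt\mu$ up to time $t_1$. We may therefore multiply the first term by $\mathbf 1_{\{\|w\|\le\ell^{40}\}}$, after which its contribution has standard deviation $\lesssim\sigma\ell^{40}$.

Each remaining term has integral zero. So in each pairing we may subtract from $\tilde W$ its value at the centre of the corresponding vortex. By Proposition 2.4(a) and (b), their total standard deviation is
$$\lesssim\sigma\Big(\ell^{1/2+\alpha}+\sum_{j<N}d_j^{-1}(\ell d_j)^\alpha\Big)\lesssim\sigma\ell^\alpha\big(\ell^{1/2}+\ell^{0.99(1-\alpha)}\big).$$
Thus, for some $c=c(\alpha)\in(0,1/2)$, with probability tending to one,
$$|\zeta_N-\Gamma|\le\ell^{2c}\varsigma,\qquad|\Gamma|\ge\ell^c\varsigma.$$
It follows that $|\zeta_N|\ge\ell^{101}=\ell^4B$ and $\varphi_N=\hat\varphi+O(\vartheta_N)$. Proposition 3.3 applies.

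*Step 2: vortex $n+1$ destabilizes vortex $n$.* Suppose (3.9) holds at level $n+1$. Write $\tau'=\tau_{n+1}$ and $\varphi'=\varphi_{n+1}$, and put
$$t_0=(\tau'+\sqrt{n+1})/\Lambda.$$
The bound on $\tau'$ in Proposition 3.3 and $\Lambda\ge10^6$ give $e^{\rho t_0}\le\ell^{-1/4}$. For $t\le t_0$, in level $n$ units,
$$v(t,x)=\Lambda\delta\,\big(\mathsf R_{-\varphi'/2}u^*\big)\Big(\Lambda t-\tau',\frac{x-y_n}\delta\Big)+O_{L^2}\big(\delta^2\ell^{50}\big).$$
Since $u^*$ conserves energy, $\|v\|\le\Lambda(\|U\|+1)\mu$ on $[0,t_0]$. So Proposition 3.2 applies with a fixed $C_0$.

Insert this expression in (1.2). By Proposition 2.4(a) and the spatial decay of $u^*$, we may replace $\nabla^2\psi_n$ by $\nabla^2\psi(y_n)$. With $s=\Lambda t-\tau'$, this gives
$$\mathcal B_{\psi_n}(v)=i\Lambda^2\delta^4\Big(\partial^2\psi(y_n)\,e^{-i\varphi'}\overline{\Sigma(s)}-\bar\partial^2\psi(y_n)\,e^{i\varphi'}\Sigma(s)\Big)+O(\delta^4\ell^{1/2}).$$
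Now apply (3.7). Extending the $s$-integral from $[-\tau',\sqrt{n+1}]$ to $\mathbb R$ produces $Y_\pm(\lambda/\Lambda)$, with an error $O(\vartheta_n)$. We also have
$$\mu^2e^{-\rho t_0}\le\delta^4e^{-\rho\tau'/\Lambda}\vartheta_n.$$
All other errors are $O(\delta^4\ell^{1/2})$, whereas $e^{-\rho\tau'/\Lambda}\ge\ell^{1/4}$. Therefore
$$\zeta_n=\Lambda\delta^4e^{-\lambda\tau'/\Lambda}\big(\Xi_{y_n}(\varphi')+O(\vartheta_n)\big).$$
In particular $|\zeta_n|\gtrsim\delta^4\ell^{1/4}$, which exceeds $\ell^4B$. So Proposition 3.3 applies at level $n$. Finally, $\varphi(e^{-\lambda t})=0$ for real $t$, which gives (4.1). $\square$

### 4.2 Steering the law of the phase

Two consecutive steps can realize any map of the form $\phi\mapsto\phi+c$ or $\phi\mapsto f(\phi)+c$. We call a finite composition of these maps a *word*. Words commute with translation by $\pi$.

**Lemma 4.2.** *The images of the uniform law under words are weakly dense among the probability measures on $\mathbb R/2\pi\mathbb Z$ that are invariant under translation by $\pi$.*

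*Proof.* Work on the quotient circle $\mathbb R/\pi\mathbb Z$. Let $\mathcal S$ be the closure of the set of words in its homeomorphism group.

For some $c$, the map $f+c$ has irrational rotation number. By Denjoy's theorem, this smooth diffeomorphism is topologically conjugate to a rotation. Its positive iterates therefore accumulate at the identity, so its inverse belongs to $\mathcal S$. Hence $\mathcal S$ is the closed group generated by $f$ and the rotations.

Let $\mathfrak g$ be the set of smooth vector fields whose flows lie in $\mathcal S$. By the Trotter formulas for sums and commutators, $\mathfrak g$ is a Lie algebra. It is closed in $C^1$ among smooth fields, and it is invariant under rotations. It contains $(1/f')\partial_\phi$, whose flow is $f^{-1}(f(\cdot)+t)$.

By Lemma 2.6, averaging rotated copies of this field shows that $\mathfrak g$ contains all real fields of frequencies $2$ and $4$. These and the constant field generate all $\pi$-periodic trigonometric polynomials under brackets. So $\mathfrak g$ contains every smooth field.

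Every orientation-preserving diffeomorphism is isotopic to the identity, so it is a uniform limit of products of flows. It therefore belongs to $\mathcal S$. Finally, every smooth positive probability density is the image of the uniform law under such a diffeomorphism. $\square$

### 4.3 Conclusion

*Step 1: choice of the positions.* Let $(\mathfrak m_j)$ be a dense sequence of $\pi$-invariant probability measures on $\mathbb R/2\pi\mathbb Z$, in which each term is repeated infinitely often. Fix a metric for weak convergence, and a small $\eta'>0$.

By Lemma 4.2, we can choose words $w_j$ successively so that $w_1\circ\dots\circ w_j$ sends the uniform law to within $1/j$ of $\mathfrak m_j$. Let $k_j$ be the total number of nonlinear steps in $w_1,\dots,w_j$.

Choose even integers $n_1<n_2<\dots$, with $n_0=n_1$, such that
$$4^{k_j}\Big(\sum_{n\ge n_j}\vartheta_n+\Lambda^{-n_j}\Big)\le2^{-j}\eta'. \tag{4.2}$$
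Realize $w_j$ by the steps $2n_j\le n<N_j$, choosing $n_{j+1}\ge N_j$. At all remaining steps take $f_n(\phi)=-\phi$. This determines the datum.

Write $G_n=f_{n_0}\circ\dots\circ f_{n-1}$. Then $G_{N_j}=w_1\circ\dots\circ w_j$. Each nonlinear step has Lipschitz constant at most $2$, and the other steps are isometries.

*Step 2: what is observed at level $n_i$.* Take $N=N_j$ and $\varepsilon=\ell_{N_j+1}$, and put $\Psi_j=G_{N_j}(\hat\varphi)$. The law of $\Psi_j$ is within $1/j$ of $\mathfrak m_j$. Set
$$e_i=\sum_{l\ge i}2^{k_l}\Big(\sum_{n\ge n_l}\vartheta_n+\Lambda^{-n_l}\Big).$$
By (4.2), $2^{k_i}e_i\le2^{1-i}\eta'$. On the event of Proposition 4.1, iterating (4.1) gives
$$\varphi_{n_i}=G_{n_i}^{-1}(\Psi_j)+O(e_i)\qquad(i\le j).$$

Next consider the times. Let $\Xi_0$ be the constant value of $|\Xi_y|$ for $|y|=6$, and define
$$T_n=\sum_{k\ge n}\frac{1}{\rho\Lambda^k}\log\frac1{\Lambda\delta_k^4\,\Xi_0}\ \lesssim\ (100/\Lambda)^n.$$
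There is no nonlinear step between $n_i$ and $2n_i$. Since $\tau_N\lesssim100^N$, (4.1) gives
$$|\tau_{n_i}-\Lambda^{n_i}T_{n_i}|\lesssim e_i+\Lambda^{n_i}(100/\Lambda)^{N_j}.$$
For fixed $i$, the last term tends to zero as $j\to\infty$.

Let $T=T_{n_0}+s_0\Lambda^{-n_0}$, which is positive for $n_0$ large. For a path $u\in\mathcal X$, let $O_i(u)$ be the field $u-\sum_{k<n_i}U_k$ at time $T_{n_i}+s_0\Lambda^{-n_i}\le T$, expressed in level $n_i$ units. By (3.9), (2.7) and the Lipschitz continuity of $u^*$ in time,
$$\big\|O_i(u)-\mathsf R_{-G_{n_i}^{-1}(\Psi)/2}\,u_*\big\|\le Ce_i \tag{4.3}$$
holds for $(u,\Psi)=(u^j,\Psi_j)$, with probability tending to one for each fixed $i$.

*Step 3: the map $\Theta$.* Let $\tilde{\mathcal C}$ be the set of pairs $(u,\Psi)$ satisfying (4.3) for every $i$. It is closed, by lower semicontinuity of the $L^2$ norm.

If $(u,\Psi)$ and $(u,\Psi')$ both belong to it, then (2.7) gives $|\Psi-\Psi'|\lesssim2^{k_i}e_i\to0$. So $\tilde{\mathcal C}$ is the graph of a function on a set $\mathcal C\subset\mathcal X$. Since the circle is compact, $\mathcal C$ is closed and this function is continuous. Define $\Theta=-\Psi/2\in\mathbb S$. For $i=1$, (4.3) is item 2 of the theorem in level $n_0$ units, provided $C\eta'\le\eta$.

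*Step 4: passage to the limit.* Given $\mathfrak m$, choose a subsequence of indices $j$ along which the law of $-\Psi_j/2$ tends to $\mathfrak m$. This choice does not depend on the noise or on the viscosity.

The vorticities of $u^j$ are bounded in $L^1\cap L^4$, so the velocities are bounded in $L^\infty$ and their gradients in $L^2$. By Definition 2.2 and (2.1), $u^j$ is the sum of a uniformly Lipschitz path in $L^2$ and a process tending to zero in probability in $C([0,T];H^{-1})$. Interpolation and Rellich's theorem give tightness in $\mathcal X$. Convergence in $\mathcal X$ allows passage to the limit in $u^j\otimes u^j$, so all accumulation points are concentrated on weak Euler solutions.

By (4.3) and the portmanteau theorem, every accumulation point of the laws of $(u^j,\Psi_j)$ is concentrated on $\tilde{\mathcal C}$. Hence $\mathbf P(\mathcal C)=1$ and $\Theta_\#\mathbf P=\mathfrak m$.

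Finally, pass to level $n_0$ units. This preserves Assumption 2.1 and the condition $\nu=O(\varepsilon)$, and it multiplies the intensities by a fixed constant. The proof is complete. $\square$

## 5. Open problems and future directions

Theorem 1.1 excludes a general selection principle by vanishing Kraichnan noise, even at the level of laws. Several questions remain.

First, we control the solution only until each vortex has deformed, and we do not describe its later turbulent evolution. We therefore do not classify all accumulation points, and we give no criterion on the datum under which the laws converge.

Second, the invariance of $\mathfrak m$ under quarter turns comes from the symmetry of the Gaussian seed, which our transfer maps preserve. Removing it would require an interaction between vortices that is even in the unstable amplitude.

Third, we assume $\nu=O(\varepsilon)$. It would be interesting to treat viscosities much larger than the noise intensity.

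## References

[AF] S. Attanasio, F. Flandoli, *Zero-noise solutions of linear transport equations without uniqueness: an example*, C. R. Math. Acad. Sci. Paris 347 (2009).

[BB] R. Bafico, P. Baldi, *Small random perturbations of Peano phenomena*, Stochastics 6 (1982).

[BG] M. Bagnara, L. Galeati, *Refined uniqueness results for 2D Euler and gSQG with rough Kraichnan noise*, arXiv:2601.05982.

[BGS] C. Bardos, Y. Guo, W. Strauss, *Stable and unstable ideal plane flows*, Chinese Ann. Math. Ser. B 23 (2002).

[CCS] M. Colombo, G. Crippa, M. Sorella, *Anomalous dissipation and lack of selection in the Obukhov–Corrsin theory of scalar turbulence*, Ann. PDE 9 (2023).

[CFMS] Á. Castro, D. Faraco, F. Mengual, M. Solera, *A proof of Vishik's nonuniqueness theorem for the forced 2D Euler equation* (2025).

[Ch] H. Choi, *Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity*, arXiv:2610.37653.

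[CLP] G. Crippa, E. Luongo, U. Pappalettera, *Zero-noise selection and large deviations in $L^\infty_tL^p_x$ for the stochastic transport equation beyond DiPerna–Lions*, arXiv:2506.06947.

[CM] M. Coghi, M. Maurelli, *Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity*, arXiv (2023).

[Co] M. P. Coiculescu, *Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$*, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.

[Fl] F. Flandoli, *Random Perturbation of PDEs and Fluid Dynamic Models*, Lecture Notes in Math. 2015, Springer, 2011.

[GGS] L. Galeati, F. Giovagnini, M. Sorella, *Non-selection of Lagrangian trajectories in the zero-noise limit for a class of stochastic regularizations*, arXiv:2606.07096.

[GL] L. Galeati, D. Luo, *Weak well-posedness by transport noise for a class of 2D fluid dynamics equations*, arXiv (2023).

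[Gr] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).

[HQSZ] T. Y. Hou, X. Qin, P. Song, W. Zhang, *A sharp uniqueness–nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations*, arXiv:2610.40552; see also arXiv:2610.40553.

[JL] S. Jiao, D. Luo, *On the pathwise uniqueness of stochastic 2D Euler equations with Kraichnan noise and $L^p$-data*, arXiv (2024).

[MB] A. Majda, A. Bertozzi, *Vorticity and Incompressible Flow*, Cambridge University Press, 2002.

[MM] A. A. Mailybaev, L. Moriconi, *Renormalization-group perspective on spontaneous stochasticity*, arXiv:2602.24221.

[MR] A. A. Mailybaev, A. Raibekas, *Spontaneously stochastic Arnold's cat*, arXiv:2111.03666.

[Vi] M. Vishik, *Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid*, Parts I and II, arXiv (2018).

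[Yu] V. I. Yudovich, *Non-stationary flows of an ideal incompressible fluid*, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).
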